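\documentclass[twoside]{amsart}
\usepackage{amssymb}
\usepackage{eucal}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exm}[equation]{Example}

\newcommand{\C}[1]{\mathcal{#1}}
\newcommand{\To}{\longrightarrow}
\newcommand{\dg}{\mathrm{dg}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Cone}{Cone}

\begin{document}

\title[Equivalences of Kuznetsov components]{Equivalences of Kuznetsov components are of Fourier--Mukai type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{14F08, 18G80, 14J45, 16E40}
\keywords{Kuznetsov component, Fourier--Mukai functor, dg enhancement, cohomology of categories, Fano manifold}

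\begin{abstract}
We prove that the orthogonal of an exceptional collection of fewer than $\dim X$ sheaves on a smooth projective variety $X$ has a strongly unique dg enhancement, and that every fully faithful exact functor from it to the derived category of a smooth projective variety is of Fourier--Mukai type. This settles Kuznetsov's conjecture on splitting functors for the Kuznetsov components of all Fano complete intersections.
\end{abstract}
\maketitle

\section{Introduction}

A triangulated category may have no model \cite{muro,mss} or several \cite{rsv}, and an exact functor between categories with models need not come from the models \cite{rvn}. The bounded derived category $D^b(X)$ of a smooth projective variety behaves well in this respect. Its dg enhancement is strongly unique \cite{lo}, and fully faithful exact functors $D^b(X)\to D^b(Y)$ are Fourier--Mukai functors \cite{orlov}. Much less is known about a semiorthogonal component $\C K\subset D^b(X)$. Kuznetsov conjectured that the projection $\pi\colon D^b(X)\to\C K$ followed by an exact equivalence onto a component of $D^b(Y)$ is a Fourier--Mukai functor \cite[Conjecture 3.7]{hpd}. The uniqueness of enhancements for such components is one of the two problems singled out in the introduction of \cite{cns}. The components of most interest in geometry are the \emph{Kuznetsov components}, which are the orthogonals of standard exceptional collections on Fano manifolds and on certain surfaces.

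In this paper we answer both questions for a class which contains most Kuznetsov components in use. All categories and functors are linear over a field $k$. We write $\C K_\dg$ for the enhancement that $\C K$ inherits from the standard one of $D^b(X)$.

\begin{thm}\label{main}
Let $X$ be a smooth projective variety over $k$, let $E_1,\dots,E_m$ be an exceptional collection of coherent sheaves with $m<\dim X$, and let $\C K=\langle E_1,\dots,E_m\rangle^\perp$.
\begin{enumerate}
\item If $\C C$ is a pretriangulated dg category and $F\colon\C K\to H^0\C C$ is exact and fully faithful, then there is a quasi-functor $\Phi\colon\C K_\dg\to\C C$, unique up to isomorphism, such that $H^0\Phi\cong F$ as exact functors.
\item The category $\C K$ has a strongly unique dg enhancement.
\item If $Y$ is a smooth projective variety and $F\colon\C K\to D^b(Y)$ is exact and fully faithful, then $F\pi$ is a Fourier--Mukai functor, and its kernel is unique up to isomorphism.
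\end{enumerate}
\end{thm}

The theorem applies to the standard component of every Fano complete intersection other than projective spaces and quadrics, in any characteristic. It applies to the orthogonal of any exceptional pair of sheaves on a threefold, hence to the Kuznetsov components of the Fano threefolds of Picard rank one and index one or two. In characteristic zero we obtain the following statement with no exceptions.

\begin{thm}\label{fano}
Let $k$ be algebraically closed of characteristic zero, and let $X$ be a Fano manifold with $-K_X=aH$ for an ample divisor $H$. Then \emph{(1)--(3)} hold for
$$\C K=\langle\C O_X,\C O_X(H),\dots,\C O_X((a-1)H)\rangle^\perp.$$
\end{thm}

Both theorems are deduced at the end of the paper from one criterion, Theorem \ref{general}. The criterion also covers many longer collections, such as ten orthogonal line bundles on an Enriques surface.

The closest earlier result is due to Li, Pertusi and Zhao \cite{lpz}. They prove strong uniqueness and the Fourier--Mukai property of equivalences for the Kuznetsov components of cubic fourfolds, Gushel--Mukai varieties and quartic double solids. Their method is to use stability conditions to present $\C K$ as the derived category of a heart. Ours needs no $t$-structure on $\C K$ and no bound on the dimension. It recovers their statements for cubic fourfolds, quartic double solids and Gushel--Mukai threefolds. We have not checked our criterion for Gushel--Mukai varieties of higher dimension. As far as we know, (2) and (3) are new for cubic threefolds, for cubics of dimension at least five, for Fano hypersurfaces of higher degree, and for Enriques surfaces. The case of (3) in which $F$ is the inclusion is in \cite{base}. We make no claim about arbitrary semiorthogonal components.

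Our argument may be compared with Muro's proof that free $\mathbb Z/4$-modules form a triangulated category without models \cite{muro}. There a model is tested on an additive category $\C A$ through the universal Toda bracket of \cite{bd}, a class in the cohomology of $\C A$ with coefficients in $\Hom(-[1],-)$, and this class is compared with the exact triangles. The same coefficients appear in our proof of uniqueness. We find a full additive subcategory of $\C K$ on which all the coefficients $\Hom(-[i],-)$, $i>0$, vanish. On it every model looks the same, and the exact triangles involve no choices. The subcategory consists of the projections of sufficiently negative sheaves, and it is large enough to control all of $\C K$.

The existence of this subcategory, shown in Section \ref{add}, is the new point. The construction in Section \ref{cohom} follows Lunts and Orlov \cite{lo}. The induction in Section \ref{exact} adapts the argument of Orlov \cite{orlov} and its refinement by Canonaco and Stellari \cite{cs}. The theorem of \cite{cs} cannot be applied to $F\pi$, since it requires that there be no negative extensions between the images of arbitrary sheaves. That fails here: if $0\to A'\to E_1^{\oplus r}\to A\to0$ is exact, then $\pi A\cong\pi A'[1]$.

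\section{The additive subcategory}\label{add}

From now on $X$ is a smooth projective variety of dimension $n\geq1$ and $\C D=D^b(\coh X)$. We write $\C H^i$ for cohomology sheaves and $(\C D^{\leq0},\C D^{\geq0})$ for the standard $t$-structure.

Recall that a \emph{semiorthogonal decomposition} $\C D=\langle\C K,\C E\rangle$ consists of strictly full triangulated subcategories with $\Hom(\C E,\C K)=0$ such that each object $A$ lies in an exact triangle
\begin{equation}\label{proj}
\rho A\To A\To\pi A\To\rho A[1],\qquad \rho A\in\C E,\quad\pi A\in\C K.
\end{equation}
The functors $\rho$ and $\pi$ are exact, and $\pi$ is left adjoint to the inclusion of $\C K$.

Let $L$ be an ample line bundle. For a coherent sheaf $A$, Serre duality identifies $\Ext^i(A,L^{-j})$ with the dual of $H^{n-i}(X,A\otimes L^j\otimes\omega_X)$. Therefore
\begin{equation}\label{serre}
\Ext^i(A,L^{-j})=0\qquad\text{for }i\neq n\text{ and }j\gg0.
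\end{equation}

\begin{defn}\label{deep}
Let $\C V\subset\coh X$ be the full subcategory of sheaves $V$ such that $\rho V\in\C D^{\geq2}$. The decomposition $\C D=\langle\C K,\C E\rangle$ is \emph{deep} if there is an ample line bundle $L$ such that $L^{-j}\in\C V$ for all $j\gg0$.
\end{defn}

We give two sufficient conditions. For sheaves $E,E'$ let $e(E,E')$ be the least $i$ with $\Ext^i(E,E')\neq0$, or $+\infty$ if there is none. The sums below are those that occur in Kuznetsov's pseudoheight \cite{height}, up to sign and a closing term.

\begin{prop}\label{chains}
Let $\C E$ be generated by an exceptional collection of coherent sheaves $E_1,\dots,E_m$. Suppose that
$$\sum_{s=1}^r\bigl(1-e(E_{i_{s-1}},E_{i_s})\bigr)\leq n-2$$
for all $r\geq0$ and all $1\leq i_0<\dots<i_r\leq m$. Then $\langle\C E^\perp,\C E\rangle$ is deep. The hypothesis holds if $m<n$.
\end{prop}

\begin{proof}
Let $c_i$ be the largest of these sums over the chains with $i_0=i$. Then $0\leq c_i\leq n-2$, and $c_i\geq1-e(E_i,E_l)+c_l$ for $l>i$. Let $L$ be ample and $W=L^{-j}$, with $j$ so large that \eqref{serre} holds for all the $E_i$. Put $W_m=W$, and define $W_{m-1},\dots,W_0$ by the mutation triangles
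$$H_i\otimes E_i\To W_i\To W_{i-1}\To H_i\otimes E_i[1],\qquad H_i=\RHom(E_i,W_i).$$
Then $W_0=\pi W$, and $\rho W$ is an iterated extension of the objects $H_i\otimes E_i$.

We show by descending induction that $H_i$ has no cohomology below degree $n-c_i$. The complex $H_i$ is an iterated extension of $\RHom(E_i,W)$ and the complexes
$$\RHom(E_i,E_l)\otimes H_l[1],\qquad l>i.$$
The former is concentrated in degree $n$. The latter have no cohomology below degree $e(E_i,E_l)+(n-c_l)-1\geq n-c_i$. This completes the induction. As $n-c_i\geq2$ and the $E_i$ are sheaves, $\rho W\in\C D^{\geq2}$.

Finally, a chain has at most $m-1$ steps and each step contributes at most $1$. This gives the last assertion.
\end{proof}

\begin{prop}\label{tilting}
Let $\C D=\langle\C K,\C E\rangle$, where $\C E$ is generated as a thick subcategory by a coherent sheaf $E$ with $\Ext^{>0}(E,E)=0$. If $\End(E)$ has global dimension at most $n-2$, then the decomposition is deep.
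\end{prop}

\begin{proof}
The functor $\RHom(E,-)$ identifies $\C E$ with the category of perfect complexes over $\End(E)$. For $W=L^{-j}$ and $j\gg0$, by \eqref{serre} it takes $\rho W$ to $\RHom(E,W)=M[-n]$, where $M$ is a module. A projective resolution of $M$ exhibits $\rho W$ as an iterated extension of objects $E'[s-n]$, with $0\leq s\leq n-2$ and $E'$ a summand of a finite sum of copies of $E$. These objects lie in $\C D^{\geq2}$.
\end{proof}

For the rest of the paper we fix a deep decomposition and a line bundle $L$ as in Definition \ref{deep}. The next proposition says that $\C V$ is large.

\begin{prop}\label{resolving}
The category $\C V$ is closed under extensions and under kernels of epimorphisms between its objects. Every bounded complex of coherent sheaves is the target of a quasi-isomorphism from a bounded complex in $\C V$.
\end{prop}

\begin{proof}
Closure under extensions is clear, as $\rho$ is exact. If $0\to A'\to V\to A\to0$ is exact with $V\in\C V$ and $\rho A\in\C D^{\geq c}$, then $\rho A'$ is an extension of $\rho V$ and $\rho A[-1]$. Hence
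\begin{equation*}\tag{a}
\rho A'\in\C D^{\geq\min(2,c+1)}.
\end{equation*}
Taking $c=2$ gives closure under kernels of epimorphisms.

A bounded complex $A$ receives a quasi-isomorphism from a bounded above complex $P$ whose terms are finite sums of line bundles $L^{-j}\in\C V$. In very negative degrees the cycles of $P$ are successive syzygies of one sheaf. By (a) they lie in $\C V$ from some point on. So for $r\ll0$ the canonical truncation $\tau_{\geq r}P$ is a bounded complex in $\C V$, and $P\to A$ factors through it.
\end{proof}

The following proposition says that the projection loses nothing on $\C V$.

\begin{prop}\label{ff}
Let $F\colon\C K\to\C T$ be a fully faithful exact functor and $G=F\pi$. Then
\begin{equation}\label{star}
G\colon\Hom(A,V)\To\Hom(GA,GV)\ \text{ is bijective for }A\in\C D^{\leq0},\ V\in\C V.
\end{equation}
In particular $\Hom(GV[i],GW)=0$ for $V,W\in\C V$ and $i>0$.
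\end{prop}

\begin{proof}
We have $\Hom(GA,GV)\cong\Hom(\pi A,\pi V)\cong\Hom(A,\pi V)$. The map in question is then the middle one in the exact sequence
$$\Hom(A,\rho V)\To\Hom(A,V)\To\Hom(A,\pi V)\To\Hom(A,\rho V[1])$$
given by \eqref{proj}. The outer groups vanish, since $\rho V$ and $\rho V[1]$ lie in $\C D^{\geq1}$. For the last assertion take $V[i]$ as the source and $W$ as the target.
\end{proof}

\begin{rem}
Let $X=\mathbb P^n$ and $\C E=\langle\C O,\dots,\C O(n-2)\rangle$. Then $\C K$ is the derived category of the Kronecker quiver with $n+1$ arrows, and Proposition \ref{ff} is a variant of the embedding of sheaves in Kronecker modules of \cite{ak}. With one more line bundle we would have $\C K\simeq D^b(k)$, and \eqref{star} would fail for $A=V=\C O(-j)$, $j\gg0$. So the bound $m<n$ in Proposition \ref{chains} cannot be improved in general.
\end{rem}

\section{Cohomology of categories and quasi-functors}\label{cohom}

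We recall what we need about dg categories, see \cite{keller,drinfeld,toen}. Essentially small categories are tacitly replaced by small ones. For dg categories $\C B$ and $\C C$, let $\rep(\C B,\C C)$ be the category of \emph{quasi-functors}. It is the full subcategory of the derived category of bimodules formed by those which take each object of $\C B$ to a module quasi-isomorphic to a representable one. Dg functors and inverses of quasi-equivalences are quasi-functors. A quasi-functor $\Phi$ induces a functor $H^0\Phi$, which is exact if $\C B$ and $\C C$ are pretriangulated.

An \emph{enhancement} of a triangulated category $\C T$ is a pretriangulated dg category $\C C$ with an exact equivalence $\varepsilon\colon H^0\C C\to\C T$. The enhancement is \emph{strongly unique} if any two, $(\C C,\varepsilon)$ and $(\C C',\varepsilon')$, are related by an invertible quasi-functor $\Phi$ with $\varepsilon'\circ H^0\Phi\cong\varepsilon$ as exact functors.

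For an additive category $\C A$ let $C^b(\C A)$ be the dg category of bounded complexes. The standard enhancement $\C D_\dg=D^b_\dg(X)$ is the dg quotient of $C^b(\coh X)$ by the acyclic complexes. We use the following facts, in which $\C C$ is pretriangulated.
\begin{enumerate}
\item[(Q1)] Restriction $\rep(C^b(\C A),\C C)\to\rep(\C A,\C C)$ is an equivalence, because $C^b(\C A)$ is the pretriangulated hull of $\C A$ \cite{keller}.
\item[(Q2)] For a full dg subcategory $\C N\subset\C B$, restriction $\rep(\C B/\C N,\C C)\to\rep(\C B,\C C)$ is fully faithful. Its essential image consists of the quasi-functors that annihilate the objects of $\C N$. If $\C B$ and $\C N$ are pretriangulated, then $H^0(\C B/\C N)$ is the Verdier quotient \cite{drinfeld,keller}.
\item[(Q3)] For $Y$ smooth and projective there is an equivalence
$$D^b(X\times Y)\simeq\rep(D^b_\dg(X),D^b_\dg(Y)),$$
under which $H^0$ of the quasi-functor attached to an object is the Fourier--Mukai functor with that kernel \cite{toen,ls}.
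\end{enumerate}

Let $\C A$ be a $k$-linear category and $M$ an $\C A$-bimodule. The \emph{Hochschild--Mitchell cohomology} $H^*(\C A,M)$ is the cohomology of the complex with terms
$$\prod_{V_0,\dots,V_p}\Hom_k\bigl(\C A(V_{p-1},V_p)\otimes\dots\otimes\C A(V_0,V_1),\,M(V_0,V_p)\bigr)$$
and the Hochschild differential \cite{mitchell}. It is the $k$-linear version of the cohomology of categories used in \cite{muro}. For two functors $G_1,G_2$ on $\C A$, the group $H^0(\C A,\Hom(G_1-,G_2-))$ consists of the natural transformations $G_1\to G_2$.

The first obstruction to lifting a functor $G\colon\C A\to H^0\C C$ to a quasi-functor is the pull-back of the universal Toda bracket to $H^3(\C A,\Hom(G-[1],G-))$. The later ones have coefficients in $\Hom(G-[i],G-)$, $i>1$. When all these coefficients vanish the lift can be written down directly.

\begin{prop}\label{lift}
Let $G\colon\C A\to H^0\C C$ be a functor such that $\Hom(GV[i],GW)=0$ for all objects $V,W$ and all $i>0$. Then there is a quasi-functor $\gamma\colon\C A\to\C C$, unique up to isomorphism, with $H^0\gamma\cong G$.
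\end{prop}

\begin{proof}
Let $\C B$ be the dg category with the objects of $\C A$ and $\C B(V,W)=\C C(GV,GW)$. In the diagram of dg functors
$$\C A\To H^0\C B\longleftarrow\tau_{\leq0}\C B\To\C C$$
the middle arrow is a quasi-equivalence by hypothesis. The diagram therefore defines the required $\gamma$.

Let $\gamma_1,\gamma_2$ be two lifts. The bar resolution of $\C A$ gives a spectral sequence
$$E_2^{p,q}=H^p\bigl(\C A,\Hom(H^0\gamma_1-,H^0\gamma_2-[q])\bigr)\Longrightarrow\Hom(\gamma_1,\gamma_2[p+q]).$$
It lies in the first quadrant by hypothesis, so $\Hom(\gamma_1,\gamma_2)=E_2^{0,0}$. Hence an isomorphism $H^0\gamma_1\cong H^0\gamma_2$ lifts to a morphism $\gamma_1\to\gamma_2$. This morphism is a quasi-isomorphism on each object, so it is invertible.
\end{proof}

The same vanishing removes the choice in the completion of a morphism of triangles, compare \cite[Proposition 1.1.9]{bbd}.

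\begin{prop}\label{fill}
Consider exact triangles
$$U\stackrel{a}\To V\stackrel{b}\To W\To U[1],\qquad U'\stackrel{a'}\To V'\stackrel{b'}\To W'\To U'[1]$$
with $\Hom(U[1],W')=0$. If $\alpha\colon U\to U'$, $\beta\colon V\to V'$ and $\delta\colon W\to W'$ satisfy $\beta a=a'\alpha$ and $\delta b=b'\beta$, then $(\alpha,\beta,\delta)$ is a morphism of triangles.
\end{prop}

\begin{proof}
There is a morphism of triangles $(\alpha,\beta,\delta')$. Since $(\delta-\delta')b=0$, the difference $\delta-\delta'$ factors through $U[1]$, so it is zero.
\end{proof}

We can now extend the lift from $\C V$ to $\C D$.

\begin{prop}\label{extend}
Let $\C C$ be pretriangulated and let $G\colon\C D\to H^0\C C$ be an exact functor satisfying \eqref{star}. Then there is a quasi-functor $\Gamma\colon\C D_\dg\to\C C$, unique up to isomorphism, such that $H^0\Gamma$ and $G$ have isomorphic restrictions to $\C V$.
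\end{prop}

\begin{proof}
Let $\C N\subset C^b(\C V)$ consist of the complexes that are acyclic as complexes of sheaves. By the last assertion of Proposition \ref{resolving} and Verdier's localization lemma, $C^b(\C V)/\C N\to\C D_\dg$ is a quasi-equivalence. By (Q1) and (Q2), restriction $\rep(\C D_\dg,\C C)\to\rep(\C V,\C C)$ is then fully faithful. So uniqueness follows from Proposition \ref{lift}.

By Proposition \ref{lift} and (Q1) there is a quasi-functor $C^b(\C V)\to\C C$ inducing an exact functor $G'\colon K^b(\C V)\to H^0\C C$ whose restriction to $\C V$ is identified with that of $G$. By (Q2) it remains to prove that $G'$ annihilates $\C N$.

Let $0\to U\stackrel{a}\to V\stackrel{b}\to W\to0$ be an exact sequence in $\C V$. Up to shift, this three-term complex is the cone of the map $\bar b\colon\Cone(a)\to W$ that extends $b$. We have exact triangles
$$GU\to GV\to G'\Cone(a)\to GU[1],\qquad GU\to GV\to GW\to GU[1],$$
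the first because $G'$ is exact and the second because $G$ is exact. By Proposition \ref{fill}, $(1,1,G'\bar b)$ is a morphism of triangles. Thus $G'\bar b$ is invertible, and $G'$ annihilates the three-term complex.

Now let $N\in\C N$. Its cycles $Z^i$ lie in $\C V$, by Proposition \ref{resolving} and descending induction on $i$. The cone of $\tau_{\leq i}N\to\tau_{\leq i+1}N$ is homotopy equivalent to a shift of the short exact sequence $Z^i\to N^i\to Z^{i+1}$. Hence $N$ is an iterated extension in $K^b(\C V)$ of shifts of such sequences, and $G'N=0$.
\end{proof}

\section{Exact functors and the ample sequence}\label{exact}

So far $G$ and $H^0\Gamma$ agree only on $\C V$. To compare them on $\C D$ we use a notion of length that takes $\rho$ into account.

\begin{defn}
For a nonzero object $A$ of $\C D$ let
$$t(A)=\max\{i:\C H^iA\neq0\},\qquad b(A)=\max\{i:A\in\C D^{\geq i}\text{ and }\rho A\in\C D^{\geq i+2}\}.$$
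The \emph{length} of $A$ is $\ell(A)=t(A)-b(A)\geq0$.

If $t(A)=0$, a \emph{cover of level $j$} of $A$ is an exact triangle
$$P\stackrel{u}\To A\stackrel{v}\To B\To P[1]$$
such that $P\in\C V$ is a finite sum of copies of $L^{-j}$, the map $\C H^0u$ is surjective, and $\Hom(A,P)=0$.
\end{defn}

Length is invariant under shift. The objects of length zero are, up to isomorphism, the shifts of the nonzero objects of $\C V$.

We record the properties of covers. Since $n\geq1$, \eqref{serre} gives
\begin{equation}\label{nohom}
\Hom(A,L^{-j})=\Hom(\C H^0A,L^{-j})=0\qquad\text{for }A\in\C D^{\leq0}\text{ and }j\gg0.
\end{equation}
By Serre vanishing,
\begin{equation}\label{sections}
\Hom(L^{-j},A)=H^0(X,\C H^0A\otimes L^j)\qquad\text{for }A\in\C D\text{ and }j\gg0.
\end{equation}
So an object with $t(A)=0$ has covers of every sufficiently large level. In a cover, $B\neq0$ because $\Hom(A,P)=0$, and $t(B)\leq-1$ because $\C H^0u$ is surjective. Moreover $b(B)\geq\min(b(A),-1)$, as $B$ is an extension of $A$ and $P[1]$. Therefore
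\begin{equation}\label{shorter}
t(B)<t(A),\qquad\ell(B)\leq\max(\ell(A)-1,0).
\end{equation}

\begin{prop}\label{natural}
Let $G_1,G_2\colon\C D\to\C T$ be exact functors, and suppose that $G_1$ satisfies \eqref{star}. Then every isomorphism $\theta\colon G_1|_{\C V}\to G_2|_{\C V}$ extends to an isomorphism of exact functors $G_1\to G_2$.
\end{prop}

\begin{proof}
By \eqref{star}, for $A\in\C D^{\leq0}$ and $V\in\C V$ we have
\begin{equation*}\tag{a}
\Hom(G_1A,G_2V)\cong\Hom(G_1A,G_1V)\cong\Hom(A,V).
\end{equation*}
We will define $\theta_A$ for the objects with $t(A)=0$. We then put $\theta_{A[i]}=\theta_A[i]$, using the isomorphisms $G_s(A[i])\cong(G_sA)[i]$, so that $\theta$ commutes with the shift. Call a morphism $\varphi\colon A\to C$ \emph{compatible} if
$$G_2\varphi\circ\theta_A=\theta_C\circ G_1\varphi.$$
Zero morphisms are compatible, and so are shifts and composites of compatible morphisms. By induction on $N$ we construct isomorphisms $\theta_A$ for all objects of length at most $N$, in such a way that all morphisms between these objects are compatible.

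\emph{The case $N=0$.} An object with $t(A)=\ell(A)=0$ is canonically isomorphic to $\C H^0A\in\C V$, and this defines $\theta_A$. We must consider morphisms $\varphi\colon V\to W[i]$ with $V,W\in\C V$. They vanish for $i<0$ and are compatible for $i=0$.

For $i=1$, $\varphi$ is the connecting morphism of an exact sequence $0\to W\to U\to V\to0$, and $U\in\C V$. By (a), $\Hom(G_1W[1],G_2V)=0$. Proposition \ref{fill} shows that $(\theta_W,\theta_U,\theta_V)$ is a morphism of triangles, so $\varphi$ is compatible.

For $i\geq2$, choose an epimorphism $P\to V$, where $P\in\C V$ is a sum of copies of $L^{-j}$ and $\Ext^i(P,W)=0$. Its kernel $V'$ lies in $\C V$, and $\varphi$ factors as $V\to V'[1]\to W[i]$. Both factors are compatible, by induction on $i$.

\emph{Definition of $\theta$ in length $N\geq1$.} Let $t(A)=0$ and $\ell(A)=N$, and choose a cover $P\to A\stackrel{v}\to B\to P[1]$. By \eqref{shorter} and the induction hypothesis, $B\to P[1]$ is compatible. So we can complete $\theta_P$ and $\theta_B$ to a morphism of triangles. This gives an isomorphism $\theta_A$ for which $v$ is compatible. It is the only morphism $G_1A\to G_2A$ with this property. Indeed, the difference of two such morphisms factors through $G_2P$, and $\Hom(G_1A,G_2P)=0$ by (a).

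We claim that
\begin{itemize}
\item[(b)] if $t(A)=0$ and $\ell(A)\leq N$, then for all $j\gg0$ there is a cover of level $j$ whose morphism $A\to B$ is compatible.
\end{itemize}
For $\ell(A)<N$ any cover will do, by \eqref{shorter} and the induction hypothesis. Let $\ell(A)=N$, with the cover chosen above. For $j\gg0$ there is an epimorphism $P'\to P$ from a finite sum of copies of $L^{-j}$. By \eqref{nohom}, the composite $P'\to A$ extends to a cover $P'\to A\stackrel{v'}\to B'\to P'[1]$ of level $j$. There is a morphism $w\colon B'\to B$ with $wv'=v$, and $w$ is compatible by the induction hypothesis. The new cover yields, as above, an isomorphism $\theta'_A$ for which $v'$ is compatible. Then $v=wv'$ is compatible for $\theta'_A$ too. Hence $\theta'_A=\theta_A$, and (b) follows.

\emph{Naturality in length $N\geq1$.} Suppose that $\varphi\colon A\to C$ is not compatible, where $A$ and $C$ have length at most $N$. We produce another such morphism in one of two ways.

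If $t(A)>t(C)$, shift so that $t(A)=0$. By (b) and \eqref{sections} there is a cover $P\to A\stackrel{v}\to B\to P[1]$ with $v$ compatible and $\Hom(P,C)=0$. Then $\varphi=\varphi'v$ for some $\varphi'\colon B\to C$, and $\varphi'$ is not compatible.

If $t(A)\leq t(C)$, shift so that $t(C)=0$. By (b) and \eqref{nohom} there is a cover $P\to C\stackrel{v}\to B\to P[1]$ with $v$ compatible and $\Hom(A,P)=0$. Put
$$d=G_2\varphi\circ\theta_A-\theta_C\circ G_1\varphi\neq0.$$
Since $\Hom(G_1A,G_2P)=0$ by (a), we get
$$0\neq G_2v\circ d=G_2(v\varphi)\circ\theta_A-\theta_B\circ G_1(v\varphi).$$
So $v\varphi\colon A\to B$ is not compatible.

In both cases we undo the shift. By \eqref{shorter}, we have replaced one of the two objects by an object of length less than $N$ with a smaller value of $t$. The source is replaced if $t(A)>t(C)$, and the target is replaced otherwise. If we repeat the process, the value of $t$ on the replaced side keeps decreasing, so after finitely many steps both objects have been replaced. We then have a morphism between objects of length less than $N$ which is not compatible. This contradicts the induction hypothesis.
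\end{proof}

We now have all that is needed for the criterion.

\begin{thm}\label{general}
If $\C D=\langle\C K,\C E\rangle$ is a deep semiorthogonal decomposition, then $\C K$ satisfies \emph{(1)--(3)} of Theorem \ref{main}.
\end{thm}

\begin{proof}
The composite $\C K_\dg\to\C D_\dg\to\C D_\dg/\C E_\dg$ is a quasi-equivalence. Inverting it gives a quasi-functor $\pi_\dg\colon\C D_\dg\to\C K_\dg$ which induces $\pi$ and restricts to the identity of $\C K_\dg$.

(1) The functor $G=F\pi$ satisfies \eqref{star} by Proposition \ref{ff}. Let $\Gamma$ be as in Proposition \ref{extend}. By Proposition \ref{natural}, $H^0\Gamma\cong G$ as exact functors. Since $G|_{\C K}\cong F$, we may take for $\Phi$ the restriction of $\Gamma$ to $\C K_\dg$. If $\Phi'$ is another lift of $F$, then $\Phi'\pi_\dg\cong\Gamma$ by the uniqueness in Proposition \ref{extend}. Restricting to $\C K_\dg$ gives $\Phi'\cong\Phi$.

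(2) Given an enhancement $(\C C,\varepsilon)$ of $\C K$, apply (1) to a quasi-inverse of $\varepsilon$. The resulting quasi-functor induces an equivalence on $H^0$, so it is invertible. It relates $(\C C,\varepsilon)$ to the standard enhancement in the required way.

(3) Apply (1) with $\C C=D^b_\dg(Y)$. Then $F\pi\cong H^0(\Phi\pi_\dg)$ is a Fourier--Mukai functor by (Q3). Any quasi-functor inducing $F\pi$ annihilates $\C E$. By (Q2) it has the form $\Phi'\pi_\dg$, and $H^0\Phi'\cong F$. Thus $\Phi'\cong\Phi$, and the kernel is unique by (Q3).
\end{proof}

Note that (2) and (3) were deduced from (1) without using that the decomposition is deep.

\begin{exm}
On a surface, the hypothesis of Proposition \ref{chains} holds for every exceptional collection of sheaves with $\Hom(E_i,E_l)=0$ for $i\neq l$. In particular (1)--(3) hold for the orthogonal of ten mutually orthogonal line bundles on an Enriques surface. By \cite{lnsz}, over an algebraically closed field of characteristic different from $2$, two Enriques surfaces are isomorphic if two such components are related by an equivalence of Fourier--Mukai type. It now suffices to have an exact equivalence.
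\end{exm}

\begin{exm}
Let $X\subset\mathbb P^{n+1}$ be a smooth hypersurface $f=0$ of degree $d$, where $3\leq d\leq n+1$. The collection $\C O_X,\dots,\C O_X(n+1-d)$ is exceptional and has fewer than $n$ members. Its orthogonal is equivalent to the homotopy category of graded matrix factorizations of $f$ \cite{orlovmf}. So this category has a strongly unique enhancement, and its exact autoequivalences correspond, up to isomorphism, to the invertible quasi-functors.
\end{exm}

It only remains to deduce the statements of the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
The decomposition is deep by Proposition \ref{chains}, so Theorem \ref{general} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fano}]
The $a$ line bundles form an exceptional collection by Kodaira vanishing. If $a<\dim X$ we apply Theorem \ref{main}. If $a\geq\dim X$, then by \cite{ko} either $X$ is a projective space and $a=\dim X+1$, or $X$ is a quadric and $a=\dim X$. In the first case $\C K=0$. In the second case $\C K$ is generated by one exceptional object or by two mutually orthogonal ones \cite{kapranov}. An exact functor on such a category, and likewise a quasi-functor on its enhancement, is determined up to isomorphism by the images of the generators, and these images may be chosen freely. So (1) holds, and (2) and (3) follow from it as in the proof of Theorem \ref{general}.
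\end{proof}

\end{document}
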